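\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\bdd}{\partial}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\cro}{\operatorname{cr}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{The Word Length of a Bridge Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a link in a closed orientable 3-manifold $M$ with $(M,L)$ irreducible, and let $\Sigma$ be any bridge surface for $(M,L)$ of genus $g$ meeting $L$ in $2b$ points. We show that the number of tetrahedra needed to triangulate $(M,L)$ is comparable to the word length of the shortest gluing map of $\Sigma$, with constants depending only on $g$ and $b$. For Heegaard surfaces and for bridge spheres, irreducibility is not needed. In particular, every $b$-bridge sphere of every link $L$ in $S^3$ is the horizontal sphere of a plat with at most $C(b)(\cro(L)+1)$ crossings, and among nontrivial knots of bounded bridge number the crossing number, the triangulation complexity and the ropelength agree up to bounded factors.
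\end{abstract}
\maketitle

\section{Introduction}

A bridge surface presents a link by a single mapping class, and a good deal of work has gone into deciding how much of this mapping class the link remembers. Most of that work concerns distance. In \cite{BS} Bachman and Schleimer show that high distance rules out simple essential surfaces, and in \cite{T} Tomova shows that it rules out simple alternative bridge surfaces. Blair, Tomova and Yoshizawa \cite{BTY} produce links of arbitrarily high distance by iterating Dehn twists, and Johnson and Moriah \cite{JM} compute the distance of highly twisted plats. Distance, however, ignores most of the mapping class. It stays bounded under all powers of a Dehn twist, for instance.

A measure that ignores nothing is the \emph{word length} $\|\Sigma\|$, the least length in the mapping class group of a gluing map for $\Sigma$. It bounds from above the number $\Delta(M,L)$ of tetrahedra in a minimal triangulation (see Cha \cite{C}) and, for a bridge sphere, the crossing number. Lower bounds are much harder. For two-bridge links they come from the minimality of reduced alternating diagrams. For lens spaces they are due to Lackenby and Purcell \cite{LP2}, who prove the analogous theorem for fibered manifolds in \cite{LP1}. For strongly irreducible Heegaard splittings, a coarser comparison between hyperbolic volume and pants distance was announced by Brock and Souto; see \cite{So}. As far as we know, the comparison with word length was open for Heegaard surfaces of genus at least two and for spheres with at least three bridges, even when the distance is high.

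We prove it for all bridge surfaces of irreducible pairs: there is a constant $C=C(g,b)$ such that
$$C^{-1}\,\Delta(M,L)\ \le\ \|\Sigma\|+1\ \le\ C\,\Delta(M,L).$$
The surface may have any distance, it need not be minimal, and the manifold need not be hyperbolic. For links in $S^3$ it follows that plat diagrams compute the crossing number up to a factor depending only on the number of bridges. It also follows that ropelength is comparable to crossing number for knots of bounded bridge number. Without a bound on the bridge number this is false \cite{CKS}. The linear lower bound is known for alternating knots \cite{D}, and the general upper bound of \cite{DEPZ} has extra logarithmic factors.

The main difficulty is that a surface of small genus, even in normal form, may pass through a triangulation an enormous number of times. Our new tool, Proposition \ref{prop:retri}, makes such a surface simplicial while multiplying the number of tetrahedra by only a constant. Both sides of the surface are rebuilt from shortest paths in one hyperbolic metric, and shortest paths rarely cross. The other arguments are rooted in earlier work. Regions between parallel normal disks have been used since Kneser, and the filling graphs of Lemma \ref{lem:rays} follow an idea of Gromov \cite{G}; see also \cite{EW}. Lemma \ref{lem:normal} is a version of the theorem of Rubinstein \cite{R} and Stocking \cite{St}, with a proof inspired by Bachman \cite{B} and by Newman's diamond lemma. Proposition \ref{prop:spine} extends Lackenby's theorem on core curves \cite{L} and borrows from his approach. Weak reduction and amalgamation come from \cite{CG,HS,Sc}. The theorem of Lackenby and Purcell on triangulations of products is used without proof.

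In Sections \ref{sec:defs}--\ref{sec:main} we work with tangles in manifolds with boundary, because the induction requires it. The last section contains the applications. Our constants are not explicit.

\section{Bridge surfaces and cell structures}\label{sec:defs}

We work in the piecewise linear category. All 3-manifolds are compact and orientable.

\begin{defin}
A \emph{pair} $(M,T)$ is a 3-manifold with a properly embedded, possibly empty, 1-manifold. It is \emph{irreducible} if every sphere that meets $T$ transversely in at most one point bounds a ball disjoint from $T$. The points in which a surface meets $T$ are its \emph{marked points}. A curve in the surface is \emph{essential} if it avoids them and bounds no disk containing at most one of them. A \emph{compressing disk} is a disk in $M-T$ that meets the surface exactly in its boundary, which is an essential curve.
\end{defin}

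The \emph{complexity} $c(F)$ of a closed orientable marked surface $F$ is the sum of $1-\chi(F'-T)$ over the components $F'$ that are not unmarked spheres. In an irreducible pair, compressing a surface lowers its complexity.

\begin{defin}
A \emph{product} is a pair $(F\times I,P\times I)$ with $P$ finite. A \emph{trivial ball} is a ball containing at most one arc, which is unknotted. A \emph{compression body} is a connected pair $(C,T)$ obtained from a product and some trivial balls by attaching 1-handles away from $T$ and from $\bdd_-C=F\times\{0\}$. We write $\bdd_+C=\bdd C-\bdd_-C$. A collection of disks is \emph{complete} if it cuts $C$ into a product and trivial balls. A \emph{spine} is a graph $\Lambda$, meeting $T$ only in one point of each arc with both ends on $\bdd_+C$, such that the exterior of $\bdd_-C\cup\Lambda$ is a product.
\end{defin}

\begin{defin}
A \emph{bridge surface} $\Sigma$ divides $(M,T)$ into compression bodies $V$ and $W$ with $\bdd_+V=\Sigma=\bdd_+W$. It is \emph{reducible} if some curve bounds compressing disks on both sides. It is \emph{strongly irreducible} if it has compressing disks on both sides and any two on opposite sides intersect.
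\end{defin}

\begin{defin}
For each $g$ and $b$, fix a genus $g$ handlebody $V_0$ containing $b$ boundary parallel arcs, and a finite generating set for the mapping class group of the marked surface $\bdd V_0$. A mapping class $\phi$ glues $V_0$ to its mirror image, producing a closed manifold, a link and a bridge surface. The \emph{word length} $\|\Sigma\|$ of a bridge surface for a closed oriented pair $(M,L)$ is the least word length $|\phi|$ for which this triple is homeomorphic to $(M,L,\Sigma)$, preserving orientation. The least number of tetrahedra in a triangulation of $M$ with $L$ in the 1-skeleton is denoted $\Delta(M,L)$.
\end{defin}

\begin{rmk}
From now on, $O(\cdot)$ hides a constant that depends only on the complexities of the surfaces in the statement at hand.
\end{rmk}

A \emph{cell structure} on a 3-manifold is obtained from finitely many balls, each with its boundary divided into polygons by a connected graph, by identifying polygons in pairs. Its \emph{size} is the total number of edges of these graphs. Two barycentric subdivisions turn a cell structure of size $s$ into a simplicial triangulation with $O(s)$ tetrahedra.

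A graph \emph{fills} a closed surface $F$ if its complementary regions are open disks and the marked points are among its vertices. If $\Gamma\subset\Gamma'$ both fill, then the walls $\Gamma\times I$ give a cell structure on $F\times I$ that induces $\Gamma$ on one end and $\Gamma'$ on the other. We call it a \emph{collar}. Its size is linear in the number of edges of $\Gamma'$, and it has an edge $v\times I$ for each vertex $v$ of $\Gamma$. Vertices of $\Gamma'$ that have valence two in $\Gamma$ need not be vertices of $\Gamma$.

\begin{defin}
Let $M$ have a simplicial triangulation with $t$ tetrahedra and with $T$ in the 1-skeleton. A polyhedron $Z\subset M$ is \emph{cheap} if $Z\cup T$ is a subcomplex of some cell structure of size $O(t)$ that agrees with the given triangulation on $\bdd M$.
\end{defin}

Cheapness is invariant under isotopies that preserve $T$ and fix $\bdd M$. A subdivision of $\bdd M$ can be undone by adding a collar, so we may subdivide freely. In particular, regular neighborhoods of cheap sets are cheap. If a surface $F$ is cheap, and $Z$ is cheap in the resulting triangulation of $M$ cut along $F$, then $F\cup Z$ is cheap in $M$. We will use these observations only $O(1)$ times in succession.

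We need four known facts.

\medskip
\textbf{Fact 1} (Haken's lemma; \cite{CG}, \cite[Theorem 1.3]{HS})\textbf{:} Let $\Sigma$ be a bridge surface for $(M,T)$. If $M$ is closed and $M-T$ is reducible, then some essential sphere of $M-T$ meets $\Sigma$ in one circle. If $(M,T)$ is irreducible and $\bdd M$ is compressible, then some compressing disk for $\bdd M$ meets $\Sigma$ in one circle.

\medskip
\textbf{Fact 2:} Call a system of arcs in a compression body \emph{vertical} if it misses some complete collection of disks and is vertical in the product that they cut off. Two vertical systems disjoint from $T$ with the same endpoints on $\bdd_-C$ are isotopic, fixing $\bdd_-C$ and $T$. Indeed, this holds for a fixed collection of disks, two disjoint complete collections have a common vertical system, and any two complete collections are joined by a sequence in which consecutive ones are disjoint.

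\medskip
\textbf{Fact 3} (Lackenby \cite{L})\textbf{:} A triangulated solid torus contains a simple closed curve that lies in the 2-skeleton, meets the interior of each face in at most ten straight arcs, and becomes a core curve when a collar is attached to the boundary.

\medskip
\textbf{Fact 4} (Lackenby and Purcell; \cite[Theorem 1.4]{LP1}, and \cite{LP2} for the torus)\textbf{:} Let $F$ be a closed orientable surface of positive genus. If a triangulation of $F\times I$ with $t$ tetrahedra induces one-vertex triangulations on both ends, then these are related by $O(t)$ flips.

\medskip

\begin{lemma}\label{lem:ends}
Let $F$ be a connected marked surface triangulated with $s$ triangles, and let $G$ be a subcomplex consisting of $O(1)$ disjoint circles and points. Then there is a filling graph $\Gamma\supset G$ with $O(1)$ edges, joined to the triangulation by a collar of size $O(s)$. Up to homeomorphism there are $O(1)$ possibilities for $(F,G,\Gamma)$.
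\end{lemma}

\begin{proof}
Delete edges outside $G$ for as long as the graph still fills and contains $G$. The result has $O(1)$ complementary regions and $O(1)$ vertices of valence one. By Euler characteristic it has $O(1)$ edges once the unneeded vertices of valence two are forgotten.
\end{proof}

\begin{lemma}\label{lem:product}
Fix a connected marked surface $(F,P)$ and a filling graph $\tau$.
\begin{enumerate}
\item The product $(F\times I,P\times I)$ has a cell structure of size $O(|\phi|+1)$ inducing $\tau$ and $\phi(\tau)$ on its ends. Conversely, if it has one of size $t$, then $|\phi|=O(t)$.
\item In a triangulated product, choose $k=O(1)$ unmarked vertices in each end. They are joined by a cheap system of $k$ arcs that is vertical for some product structure.
\end{enumerate}
\end{lemma}

\begin{proof}
For each generator of $\Mod(F,P)$, fix a cell structure on the product that runs from $\tau$ to its image. Stacking these blocks proves the first half of (1).

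The converse is trivial when $\Mod(F,P)$ is finite. When $P$ is empty it follows from Fact 4, since the flip graph is quasi-isometric to the mapping class group. Otherwise $\chi(F-P)<0$, and we give each point of $P$ cone order seven. The resulting hyperbolic orbifold has a finite characteristic cover by a surface $\widetilde F$. The cell structure lifts to $\widetilde F\times I$, so by Fact 4 a lift of $\phi$ has length $O(t)$ in $\Mod(\widetilde F)$. The group of lifts is undistorted in $\Mod(\widetilde F)$ by \cite[Theorem 9.1]{RS}, so $|\phi|=O(t)$.

For (2), fix $k$ unmarked vertices of $\tau$, subdividing if necessary, and choose the blocks to contain vertical arcs joining these vertices. By Lemma \ref{lem:ends} there are products of size $O(t)$ from the two given ends to copies $h_0(\tau)$ and $h_1(\tau)$, in which vertical arcs join the chosen vertices to the fixed ones. By (1), $|h_0^{-1}h_1|=O(t)$. Join the two products by a stack of $O(t)$ blocks. The result contains the required arcs, and it is homeomorphic to the original product by a map that is the identity on the boundary.
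\end{proof}

\section{Retriangulating along a surface}\label{sec:retri}

Let $R$ be a compact triangulated surface. Remove its vertices and make each triangle an ideal hyperbolic triangle, gluing so that the points of tangency of the inscribed circles match. Each triangle contains three horoball sectors that touch at these points. The sectors at a vertex $v$ form a cusp neighborhood $H_v$. The interiors of the $H_v$ are disjoint, and each edge is covered by the neighborhoods of its endpoints.

\begin{defin}
A \emph{ray} is a geodesic running from a point out to a vertex, each compact subarc of which is a shortest path. If $U$ is a set of vertices, a \emph{$U$-ray} is a shortest path to $\bigcup_{v\in U}H_v$, continued straight up the cusp.
\end{defin}

The signed distance to $\bigcup_{v\in U}H_v$ is 1-Lipschitz and decreases at unit speed along a $U$-ray. So $U$-rays are rays, and every edge is a union of two rays. A shortest path that can be prolonged as a shortest path is the only one between its endpoints. Hence:
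\begin{equation}\label{eq:rays}
\text{\emph{away from the vertices, the intersection of two rays is connected.}}
\end{equation}
For the same reason, two $U$-rays are nested or meet only at their endpoints.

\begin{lemma}\label{lem:rays}
Let $R$ be connected. If $\bdd R\neq\emptyset$, let $U$ be the set of vertices in $\bdd R$, and otherwise let $U$ be any nonempty set of vertices. Put $Y=U\cup\bdd R$. Then adding at most $2\dim H_1(R,Y;\Z/2)$ $U$-rays to $Y$ gives a graph whose complementary regions are open disks.
\end{lemma}

\begin{proof}
The group $H_1(R,Y;\Z/2)$ is generated by paths between vertices of $U$. Measure the length of such a path outside the cusp neighborhoods of depth one at $U$, which are disjoint. We claim that paths consisting of two $U$-rays already generate. If not, take a shortest path whose class is outside their span. Its two halves are shortest paths from its midpoint to the cusp neighborhoods. Otherwise a shortcut would write its class as the sum of the classes of two shorter paths. So this path consists of two $U$-rays, a contradiction.

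Choose a basis of such paths, and let $Y'$ be their union with $Y$. The exact sequence of the triple gives $H_1(R,Y';\Z/2)=0$. By duality $H^1(R-Y';\Z/2)=0$, so the regions are disks.
\end{proof}

\begin{defin}
Let $S$ be a closed orientable surface in the interior of $M$, and let $G$ be a graph meeting $S$ in finitely many points. A \emph{prism structure} for $S\cup G$ is a cell structure on $M$ in which $S\cup G$ is a subcomplex, $S$ is triangulated, and certain 3-cells are designated as \emph{prisms}. A prism has the form $(\text{triangle})\times I$ and has its two horizontal faces, and no others, in $S$. Prisms are glued to each other preserving the $I$-fibers. The remaining 3-cells form the \emph{guts}, and we require $G$ to lie in the guts. The \emph{size} of the prism structure is the size of the guts.
\end{defin}

No bound is placed on the number of prisms.

\begin{prop}\label{prop:retri}
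Suppose $S\cup G$ has a prism structure of size $s$. Let $n\geq1$ bound the number of components of $S$, its total genus, and $|S\cap G|$. Then $S\cup G$ is a subcomplex of a cell structure that is unchanged on $\bdd M$ and has size at most a universal constant times $n(s+n)$.
\end{prop}

\begin{proof}
The constants in this proof are universal. Cut $M$ along $S$, creating two copies $S^+$ and $S^-$. Glue the base triangles of the prisms together whenever the prisms share a vertical face. This gives a triangulated surface $R$, and the prisms form an $I$-bundle over $R$. The associated $\bdd I$-bundle $\widehat R$ maps to $S^+\sqcup S^-$, injectively except at its boundary vertices. There are at most $n$ closed components of $R$, and we move one prism from each into the guts. Now every component of $R$ has boundary, and $\bdd R$ has $O(s+n)$ edges. Comparing the Euler characteristics of $\widehat R$ and $S^+\sqcup S^-$ shows that $\dim H_1(R,\bdd R;\Z/2)=O(s+n)$.

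Let $U$ be the set of boundary vertices of $R$. Lemma \ref{lem:rays} gives a cell structure on $R$ whose edges are those of $\bdd R$ together with $O(s+n)$ pieces of $U$-rays. Replace the prisms by the $I$-bundles over these cells. Together with the guts, this gives a cell structure of size $O(s+n)$ on the cut manifold. Let $\Gamma^\pm\subset S$ be its 1-skeleton on $S^\pm$.

\medskip
\noindent Claim: Each of $\Gamma^+$ and $\Gamma^-$ is a union of $O(s+n)$ rays of $S$.

\noindent Proof: This is clear for edges of the old triangulation. Consider a lift to $\widehat R$ of a $U$-ray, say in $S^+$, and let $\widehat U\subset S^+$ be the set of boundary vertices of $\widehat R$. The cusp neighborhoods at $\widehat U$ cover $\bdd\widehat R$. So a path in $S^+$ that starts in $\widehat R$ cannot leave $\widehat R$ before reaching one of them, and until then it projects isometrically to $R$. Thus the lift is a $\widehat U$-ray of $S^+$. $\square$

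\medskip
Apply Lemma \ref{lem:rays} to each component of $S$, using $O(n)$ vertices in all. Include the points of $S\cap G$ and, in each component, a vertex of $\Gamma^+$ and a vertex of $\Gamma^-$, with at least two vertices in total. We obtain a filling graph $\mu$ made of $O(n)$ rays. By the claim and \eqref{eq:rays}, the graphs $\Gamma^\pm\cup\mu$ have $O(n(s+n))$ edges. They fill, since $\mu$ meets $\Gamma^\pm$ in each component.

Now reglue $S^-$ to $S^+$ through four collars, following the inclusions
$$\Gamma^-\ \subset\ \Gamma^-\cup\mu\ \supset\ \mu\ \subset\ \mu\cup\Gamma^+\ \supset\ \Gamma^+ .$$
An edge of $G$ that ends on $S^\pm$ lies in the guts, so it ends at a vertex of both $\Gamma^\pm$ and $\mu$. It therefore continues vertically to the middle level. The resulting manifold, with this middle level and the extended graph, is homeomorphic to $(M,S,G)$ relative to $\bdd M$.
\end{proof}

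Suppose $S$ is transverse to a triangulation. A region of a face cut along $S$ is a \emph{bigon} if it is bounded by one arc of $S$ and one segment of an edge. It is a \emph{rectangle} if it is bounded alternately by two arcs and two segments.

\begin{lemma}\label{lem:disks}
Let $S$ be a closed orientable surface with $O(1)$ components in a triangulated pair. Suppose that $S$ meets each face in arcs, that each face contains $O(1)$ bigons, and that $S$ meets each tetrahedron in disks. Then $S$ is cheap. So is the union of $S$ with one unknotted arc that joins two disks across a region of a tetrahedron.
\end{lemma}

\begin{proof}
In each face, the tree dual to the arcs has $O(1)$ leaves. So the regions that are not rectangles have $O(1)$ sides in total. Triangulate each disk of $S$ by coning from its center, and fiber each rectangle by intervals running between its two arcs.

Each region $Q$ of a tetrahedron cut along $S$ is a ball. If $Q$ meets the faces only in rectangles, then it is a product between two disks, and we divide it into prisms around a central fiber. Otherwise the rectangles on $\bdd Q$ form strips. Each strip runs between two disks, possibly equal, and together with the triangles adjacent to it forms a disk in $\bdd Q$. Push this disk into $Q$, and divide the region it sweeps out into prisms, one for each rectangle, all sharing a vertical edge between the centers. What remains of $Q$ is a ball. Its boundary consists of the regions that are not rectangles, one triangle for each of their arcs, and two vertical faces for each strip. These balls have total size $O(t)$, and we take them as the guts.

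For each segment of $T$ between two marked points, move one adjacent prism, if there is one, into the guts. The extra arc can be taken to be a central fiber, which we treat in the same way, or the cone in a guts ball on two of its vertices. Now apply Proposition \ref{prop:retri}.
\end{proof}

\section{Strongly irreducible surfaces and spines}

\begin{lemma}\label{lem:normal}
Let $(M,T)$ be a triangulated irreducible pair other than $(S^3,\emptyset)$. Let $S$ be either a closed orientable incompressible surface without unmarked spheres, or a strongly irreducible bridge surface. Then $S$ is cheap.
\end{lemma}

\begin{proof}
We may assume that $T\cup\bdd M$ is a full subcomplex. No component of $S$ lies in a ball disjoint from $T$. A \emph{position} is a surface transverse to the triangulation and isotopic to $S$ by an isotopy that fixes a neighborhood of $T$. We identify positions that are isotopic through positions. The \emph{weight} of a position is the number of its intersections with edges, followed lexicographically by the number of its circles of intersection with faces. A \emph{local disk} for a position has interior disjoint from the position and is of one of the following kinds:
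\begin{itemize}
\item a \emph{face disk} lies in a face and is bounded by a circle of the position;
\item a \emph{cell disk} lies inside a tetrahedron and is bounded by a curve that bounds no disk in the part of the position in that tetrahedron;
\item an \emph{edge disk} lies in a tetrahedron, is bounded by an arc of the position and a segment of an edge not in $T$, and meets the 2-skeleton only in this segment.
\end{itemize}
A local disk is \emph{honest} if it is a compressing disk. Any other local disk $D$ \emph{reduces} the position $S$ to a position $S/D$ of smaller weight. For an edge disk we push $S$ across $D$. For a face or cell disk we replace the disk that $\bdd D$ bounds in $S-T$ by $D$, pushed off the face if necessary; this is an isotopy by irreducibility. The positions obtained by finitely many reductions are the \emph{descendants} of $S$. We will use the following observation.

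\medskip
\noindent$(\dagger)$ If the part of $S$ in a tetrahedron, or in any ball, has a component that is not a disk, then it has a cell disk disjoint from any finite number of given cell disks.

\medskip
Indeed, among the boundary curves of such components choose one that is innermost on the boundary of the ball. Push the disk it bounds slightly into the ball and around the disk components that are in the way.

A position with no local disks meets the faces in arcs, and meets the tetrahedra in disks by $(\dagger)$. All its bigons lie along $T$. So it is cheap by Lemma \ref{lem:disks}. This settles the incompressible case, since there we can reduce until no local disk remains.

Now let $S$ be strongly irreducible. Say that a position has \emph{color} $V$ if it or one of its descendants has an honest local disk on the $V$ side, and similarly for $W$. By the last paragraph we may assume that every position has a color.

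\medskip
\noindent Claim 1: Some position has both colors.

\noindent Proof: Suppose not. Then a position has the same color as all its descendants. We check that the color is constant along a generic isotopy. At a tangency with an edge, or a center tangency with a face, one of the two positions descends from the other.

A saddle tangency is an isotopy along a disk $E$ that meets a face in an arc $\beta$. Push $\beta$ across the face until it lies along an edge not in $T\cup\bdd M$, pushing over that edge the curves in its way and the two arcs at its ends. Retracting these fingers is a sequence of reductions, and gives the position before the saddle. In the new position $E$ is an edge disk. Reducing along $E$ and then retracting the fingers gives the position after the saddle. So both descend from one position.

Finally, suppose that the surface passes a vertex. Tube the earlier position to the link of the vertex. The result reduces to the earlier position, and is joined to the later one by an isotopy that avoids the vertices.

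So all positions have the same color. But a compressing disk on either side can be shrunk into a tetrahedron, a contradiction. $\square$

\medskip
Let $S$ be a position of least weight that has both colors. Color each honest local disk by its side, and each other local disk $D$ by the unique color of $S/D$. Both colors occur.

\medskip
\noindent Claim 2: Disjoint local disks $D$ and $E$ have the same color.

\noindent Proof: If both are honest, this is strong irreducibility. If only $D$ is honest, then it is still an honest local disk for $S/E$. If neither is honest, then performing the two operations in either order gives the same surface. Here the second operation is omitted if the first has discarded its disk's intersection with $S$ or has made it trivial in its tetrahedron. So $S/D$ and $S/E$ coincide, or one descends from the other, or they have a common descendant. $\square$

\medskip
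A face disk is disjoint from every other local disk, so by Claim 2 there is none, and $S$ meets the faces in arcs. By $(\dagger)$ and Claim 2, all cell disks have the same color. So there is an edge disk $E$ whose color differs from that of every cell disk, and there is a local disk $D$ whose color differs from that of $E$. By Claim 2, every local disk meets $D$ or $E$.

A bigon along an edge not in $T$ can be pushed slightly into a tetrahedron to give an edge disk. Hence its segment meets the segment of $E$, or that of $D$ if $D$ is an edge disk. So each face contains at most $6+|S\cap T|$ bigons.

Every cell disk meets $E$. By $(\dagger)$, the surface $S$ meets all tetrahedra in disks, except perhaps the one containing $E$. By $(\dagger)$ again, it meets that tetrahedron in disks once a neighborhood of $E$ is removed. So there is at most one exceptional piece, an annulus that is boundary compressed by $E$. Such an annulus is obtained by tubing two disks along an unknotted arc. Lemma \ref{lem:disks} applies to the untubed surface together with this arc, so $S$ is cheap.
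\end{proof}

We turn to compression bodies. A compressing disk cannot be made cheap while keeping the boundary triangulation, since its boundary may be very long. We show that the dual arc can.

\begin{lemma}\label{lem:cocore}
Let $(C,T)$ be a triangulated irreducible compression body with $S=\bdd_+C$ compressible, other than a solid torus with $T$ empty. Then there are a compressing disk $D$ for $S$, a surface $S'$ obtained by compressing $S$ along $D$ and pushing into the interior, and a cocore arc $a$ of $D$ with ends on $S'$, such that $S'\cup a$ is cheap.
\end{lemma}

\begin{proof}
Let $\ell$ be the least number of times that the boundary of a compressing disk meets the edges, and let $D$ be a normal compressing disk realizing $\ell$. Let $C'$ be $C$ cut along $D$, with \emph{scars} $D^+$ and $D^-$. Since $D$ is essential and we have excluded the solid torus,
\begin{equation}\label{eq:noball}
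\text{\emph{no component of $C'$ is a ball disjoint from $T$.}}
\end{equation}

The triangulation cuts $C'$ into cells. The \emph{parallel} cells are the segments between consecutive points of $D$ on an edge, the rectangles between parallel normal arcs, and the regions between parallel normal disks. A thin neighborhood of their union is an $I$-bundle $B$, disjoint from $T$, with horizontal boundary in the scars. Let $B_S$ be the union of the components of $B$ that meet $S$. The frontier of $B_S$ consists of vertical disks and annuli.

Give each normal arc of $\bdd D$ length one, so that fibers of $B\cap S$ join corresponding points, and give the fibers length zero. Consider a simple closed curve of length $\lambda$ made of two fibers and of arcs of $\bdd D$. Each passage of this curve through a face has length at least one, except for at most two passages that return to the edge they came from. If there is such a passage, an isotopy removes two intersections with the edges. So the curve is isotopic in $S-T$ to one meeting the edges at most $\lambda$ times. In particular, if it bounds a compressing disk then $\lambda\geq\ell$.

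A subdisk of a scar, cut off by an arc, is \emph{small} if it contains less than half the length of $\bdd D$. A \emph{product disk} is a disk in $C'-T$ whose boundary consists of two fibers of $B\cap S$ and two arcs in the scars, each of which cuts off a small disk. The frontier disks of $B_S$ are product disks. Indeed, if $B$ has thickness $\epsilon$, then each of their arcs cuts off a length that exceeds an integer by $2\epsilon$.

\medskip
\noindent Claim 1: Every product disk $E$ cuts off a ball disjoint from $T$ that meets the scars in exactly two small disks. We call this ball the \emph{flap} of $E$.

\noindent Proof: If the two arcs of $E$ lie in different scars, let $\delta$ and $\delta'$ be the small disks that they cut off. If they lie in the same scar, let $\delta$ and $\delta'$ be the disjoint disks that they cut off. Push $\delta\cup E\cup\delta'$ off the scars. We get a disk in $C$, disjoint from $D$, whose boundary has length less than $\ell$. So it is not a compressing disk, and by irreducibility it cuts off a ball disjoint from $T$. This ball misses $D$ because $\bdd D$ is essential. Pulling the disk back to $E$ enlarges the ball to one that meets the scars in $\delta\cup\delta'$.

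It remains to see that $\delta$ and $\delta'$ are small when they lie in the same scar. Replacing $\delta$ in $D$ by $E$ together with a parallel copy of $\delta'$ gives a disk isotopic to $D$. So $\delta'$ contains at least as much of $\bdd D$ as $\delta$ does. By symmetry they contain equal amounts, and both are small. $\square$

\medskip
\noindent Claim 2: Each component $X$ of $B_S$ lies in the flap of one of its own frontier disks.

\noindent Proof: Suppose all these flaps lie outside $X$. Join the frontier annuli of $X$ to $X\cap S$ by disjoint vertical rectangles. The frontier in $X$ of a thin neighborhood of an annulus and its rectangle is a product disk. On the side of the annulus it cuts off very short arcs of $\bdd D$, so its flap is on that side. Now remove all these flaps, and those of the frontier disks, from the component of $C'$ containing $X$. This does not change the homeomorphism type. It leaves an $I$-bundle in $X$ whose horizontal boundary consists of disks. This is a ball, contrary to \eqref{eq:noball}. $\square$

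\medskip
By \eqref{eq:noball}, the flaps of two frontier disks are nested or disjoint. Let $C_0$ be $C'$ with the maximal ones removed. By Claim 2, $C_0$ is a union of components of the exterior of $B_S$.

\medskip
\noindent Claim 3: Some normal disk of $D$ is adjacent to $C_0$ on both sides.

\noindent Proof: Regard $C_0\cap D^+$ and $C_0\cap D^-$ as subsets of $D$. Each is connected, being the complement of some disjoint small disks. Suppose the two subsets are disjoint. Then the second lies in a small disk $\delta^+$ removed from $D^+$, and the first lies in a small disk $\delta^-$ removed from $D^-$. The connected set $D-\delta^+$ contains the first subset and misses the second, so it lies in $\delta^-$. Thus two small disks cover $D$, which is absurd. So the subsets share a point. The cells of $C'$ on both sides of this point meet $C_0$, and hence so do the regions on both sides of any normal disk containing the point. $\square$

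\medskip
Let $Z$ be the subcomplex consisting of $S$, $D$, and the cells whose interiors miss $C_0$. Let $S'$ be the frontier of a regular neighborhood of $Z$. The side of $S'$ away from $Z$ is a shrunken copy of $C_0$. Let $a$ be a short arc with ends on $S'$ that crosses the center of the normal disk of Claim 3. Removing the flaps is an isotopy of $C'$ into itself, supported away from the ends of $a$. So $S'$ and $a$ are as in the statement, and it remains to see that they are cheap.

A region between parallel normal disks of $D$ either lies in $Z$ or belongs to a component of $B$ contained in $C_0$. In the first case it misses $S'$. In the second it meets $S'$ in two normal disks. Each tetrahedron has at most six other regions. Each of these has boundedly many faces, and its intersection with $S'$ is determined by which of its cells lie in $Z$. So, up to the number of parallel copies of normal disks, there are only finitely many possibilities for the intersection of $S'\cup a$ with a tetrahedron. Divide the regions between parallel normal disks of $S'$ into prisms, except for those that meet $a\cup T$, of which we need set aside only one for each edge of $a\cup T$. The remaining regions can be divided, compatibly along the faces, into cells of total size $O(t)$. Proposition \ref{prop:retri} completes the proof.
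\end{proof}

\begin{prop}\label{prop:spine}
Every triangulated irreducible compression body $(C,T)$ has a cheap spine with $O(1)$ edges, not counting vertices of valence two.
\end{prop}

\begin{proof}
We induct on $c(\bdd_+C)$. A product has empty spine, and a trivial ball has a point as a spine.

Suppose $C$ is a solid torus and $T$ is empty. Pass to the dual cell structure, divide each 2-cell into triangles by a zigzag of diagonals, and subdivide barycentrically. This gives a triangulation with $O(t)$ tetrahedra in which each edge lies in $O(1)$ faces. Subdividing its faces along the curve of Fact 3 gives a cell structure of size $O(t)$. Collars restore the boundary triangulation and make the curve a core.

In the remaining cases Lemma \ref{lem:cocore} applies. The side of $S'$ away from $\bdd_+C$ consists of at most two compression bodies of smaller complexity. By induction they have cheap spines, whose union we call $\Lambda_0$. The region between $S'$ and a derived neighborhood of $\bdd_-C\cup\Lambda_0$ is a product with $O(t)$ tetrahedra. By Lemma \ref{lem:product}(2), the ends of $a$ extend cheaply by vertical arcs across this product. Continue these arcs through the neighborhood to $\bdd_-C\cup\Lambda_0$, creating no new intersections with $T$. The union of $\Lambda_0$ and the extended arc is a cheap spine.
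\end{proof}

\section{Main Theorem}\label{sec:main}

\begin{theorem}\label{thm:cheap}
Every bridge surface $\Sigma$ for a triangulated irreducible pair $(M,T)$ is cheap.
\end{theorem}

\begin{proof}
If $(M,T)=(S^3,\emptyset)$, then $\Sigma$ is standard by Waldhausen's theorem \cite{W}, and the result is clear. Otherwise we induct on $c(\Sigma)$.

If $\Sigma$ is incompressible to one side, then it bounds a regular neighborhood of a boundary component or of a point of $T$, so it is cheap. If it is strongly irreducible, apply Lemma \ref{lem:normal}. If it is reducible, then the reducing sphere bounds a ball disjoint from $T$. By Waldhausen's theorem, $\Sigma$ is a stabilization of a simpler bridge surface. Stabilization is unique up to isotopy and can be performed inside one tetrahedron, so $\Sigma$ is cheap by induction.

We may now assume that $\Sigma$ is not reducible and that there are nonempty collections of compressing disks $\mcD\subset V$ and $\mcE\subset W$, all disjoint. Let $F$ be the result of compressing $\Sigma$ along both collections, and choose them to minimize $c(F)$.

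We can arrange that $F$ has no unmarked sphere. If such a sphere had scars from both collections, then a curve separating the two kinds would show that $\Sigma$ is reducible. If it has scars from one collection only, then some disk of that collection leaves exactly one scar on it. This is not the only disk of the collection, and discarding it removes the sphere without changing $c(F)$.

Let $\Sigma_1$ and $\Sigma_2$ be the results of compressing $\Sigma$ along $\mcD$ alone and along $\mcE$ alone, pushed into $V$ and $W$ respectively. The surface $F$ divides $M$ into $M_1\supset\Sigma_1$ and $M_2\supset\Sigma_2$, and the components of $\Sigma_i$ are bridge surfaces for the components of $M_i$. Let $C_i$ be the union of compression bodies between $\Sigma_i$ and $F$. Thus $C_1$ is $\Sigma_1\times I$ with 2-handles attached along $\mcE$, and $C_1$ is not a product.

\medskip
\noindent Claim 1: $F$ is incompressible.

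\noindent Proof: Suppose $F$ compresses, say in $M_1$. The sphere part of Fact 1 is not needed here: a sphere in $M_1-T$ bounds a ball in $M-T$, and if this ball contained a component of $F$, then an innermost circle argument would let us work with a compressing disk for that component in the same way. So, by Haken's lemma, $F$ has a compressing disk in $M_1$ that meets $\Sigma_1$ in one circle. It consists of a spanning annulus in $C_1$ and a disk $D$ on the other side. By the usual innermost circle and outermost arc surgeries, the annulus misses a complete collection $\mcE'$ for $C_1$, and $\mcE'$ is nonempty.

By Fact 2 we may isotope $\mcE'$ and the annulus off the vertical tubes in $C_1$ that lie over the scars of $\mcD$. Then $\mcD\cup\{D\}$ and $\mcE'$ are disjoint nonempty collections in $V$ and $W$. Up to unmarked spheres, compressing along them gives a compression of $F$. This contradicts the minimality of $c(F)$. $\square$

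\medskip
By Lemma \ref{lem:normal}, $F$ is cheap. Since $F$ is incompressible and has no unmarked spheres, the pairs $(M_i,T\cap M_i)$ are irreducible. Each component of $\Sigma_i$ has smaller complexity than $\Sigma$, so $\Sigma_i$ is cheap in $M_i$ by induction. By Proposition \ref{prop:spine}, $C_i$ has a cheap spine $\Lambda_i$. It misses $T$, because all arcs of $T$ in $C_i$ are vertical. After subdividing and moving endpoints to adjacent vertices, we may assume that $\Lambda_1$ and $\Lambda_2$ meet $F$ in disjoint sets.

\medskip
\noindent Claim 2: For any spines with disjoint endpoints, $V$ is isotopic to
$$\big(M_1-\operatorname{int}N(\Lambda_1)\big)\cup N(\Lambda_2).$$

\noindent Proof: This holds by construction when $\Lambda_1$ and $\Lambda_2$ are the cocores of $\mcE$ and $\mcD$. In general, the displayed set is isotopic to the union of $M_1-\operatorname{int}C_1$ with a neighborhood of $\Lambda_2$, extended by vertical arcs through $C_1$. By Fact 2, its isotopy class does not depend on $\Lambda_1$. The same argument for its complement shows that it does not depend on $\Lambda_2$. $\square$

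\medskip
The boundary of this set is cheap, and therefore so is $\Sigma$.
\end{proof}

\begin{rmk}
In Claim 1 we may always choose a side on which Fact 1 applies as stated. If $M_1-T$ and $M_2-T$ are both irreducible, there is nothing to check. Otherwise, Haken's lemma holds in the following form, which is the one proved in \cite{CG} and \cite[Theorem 1.3]{HS} and which needs no irreducibility: any compressing disk for the boundary can be replaced, after surgeries along spheres, by one with the same boundary that meets the bridge surface in one circle. Claim 1 uses only this form.
\end{rmk}

\begin{theorem}\label{thm:main}
Given $g$ and $b$, there is a constant $C$ with the following property. Let $L$ be a possibly empty link in a closed orientable 3-manifold $M$, and let $\Sigma$ be a bridge surface for $(M,L)$ of genus $g$ with $2b$ marked points. Suppose that $(M,L)$ is irreducible, or that $L$ is empty, or that $\Sigma$ is a sphere. Then
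$$C^{-1}\,\Delta(M,L)\ \le\ \|\Sigma\|+1\ \le\ C\,\Delta(M,L).$$
\end{theorem}

\begin{proof}
Fix a cell structure on $V_0$, inducing a graph $\tau$ on its boundary. The first inequality follows by joining two copies of $V_0$ with the product of Lemma \ref{lem:product}(1).

For the second, let $t=\Delta(M,L)$, and suppose first that $(M,L)$ is irreducible. By Theorem \ref{thm:cheap} and Proposition \ref{prop:spine}, there is a triangulation with $O(t)$ tetrahedra that contains spines of $V$ and $W$, each with $O(1)$ edges. After subdividing, it also contains regular neighborhoods $V^*$ and $W^*$ of these spines, together with one dual disk for each of their edges. The region between $V^*$ and $W^*$ is a product whose levels are isotopic to $\Sigma$.

Apply Lemma \ref{lem:ends} to $\bdd V^*$, taking $G$ to be the boundaries of the dual disks. The handlebody $V^*$ and its arcs are recovered from $(\bdd V^*,G)$ by attaching 2-handles and trivial balls. So, up to orientation preserving homeomorphism, there are $O(1)$ possibilities for $V^*$ together with its arcs and the graph $\Gamma$. For each possibility, fix a homeomorphism from $V_0$ and a cell structure on a product running from $\Gamma$ to the image of $\tau$. Do the same for $W^*$ and the mirror image of $V_0$.

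We obtain homeomorphisms $h_V$ and $h_W$ onto $V^*$ and $W^*$, and a cell structure of size $O(t)$ on the product between them that induces $h_V(\tau)$ and $h_W(\tau)$ on its ends. The product identifies its two ends, and $\phi=h_W^{-1}h_V$ is then a gluing map for $\Sigma$. By Lemma \ref{lem:product}(1), $|\phi|=O(t)$.

In the other two cases, Fact 1 writes $\Sigma$ as a connected sum of $O(1)$ bridge surfaces $\Sigma^i$. Each is a bridge surface for an irreducible pair, or is the genus one splitting of $S^2\times S^1$. The generators for each summand can be represented by homeomorphisms fixing a disk, so $\|\Sigma\|=O(1+\sum_i\|\Sigma^i\|)$. Each summand has a triangulation with $O(t)$ tetrahedra. For a split link in $S^3$ this is clear, since the summands are sublinks. For empty $L$ it follows from \cite{Ma}: Matveev's complexity is at most $\Delta$, is additive under connected sum, and differs from $\Delta$ by a bounded amount on closed prime manifolds. Now apply the irreducible case to the summands.
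\end{proof}

\section{Plats and high distance bridge surfaces}

\begin{cor}\label{cor:plat}
Given $b$, there is a constant $C$ such that, for every link $L$ in $S^3$ and every $b$-bridge sphere $\Sigma$ for $L$, the pair $(L,\Sigma)$ is isotopic to a $2b$-plat with at most $C(\cro(L)+1)$ crossings together with its horizontal sphere. Moreover, the ratios of $\cro(L)+1$, $\|\Sigma\|+1$ and $\Delta(S^3,L)$ are at most $C$.
\end{cor}

\begin{proof}
Take $V_0$ to be the ball containing the caps of a plat, and take the standard half twists as generators. A word of length $N$ then gives a plat with $N$ crossings, so $\cro(L)\leq\|\Sigma\|$. A minimal diagram can be made connected by adding $O(1)$ crossings. The projection sphere, with a bubble at each crossing, then gives a cell structure of size $O(\cro(L)+1)$ that contains $L$. So $\Delta(S^3,L)=O(\cro(L)+1)$, and Theorem \ref{thm:main} completes the cycle of inequalities.
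\end{proof}

\begin{cor}
Given $b$, there is a constant $C$ such that the ropelength of every nontrivial knot $K$ of bridge number at most $b$ lies between $C^{-1}\cro(K)$ and $C\cro(K)$.
\end{cor}

\begin{proof}
Up to universal factors, ropelength equals the least length $\lambda$ of a representative in the cubic lattice \cite{DEJ}. A $2b$-plat with $N$ crossings has a lattice representative of length $O(N+1)$, so $\lambda=O(\cro(K))$ by Corollary \ref{cor:plat}.

Conversely, enclose a lattice representative of length $\lambda$ in a lattice cube whose side is a power of two and is at most $4\lambda$. Repeatedly divide into eight any cube of side greater than one that meets the knot. The number of cubes of side $2^j$ that get divided is $O(1+\lambda/2^j)$, so we end with $O(\lambda)$ cubes. Together with the outside ball they form a cell structure of size $O(\lambda)$ with $K$ in its 1-skeleton. Hence $\Delta(S^3,K)=O(\lambda)$, and $\cro(K)=O(\lambda)$ by Corollary \ref{cor:plat}.
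\end{proof}

A closed orientable 3-manifold has only finitely many Heegaard splittings of a given genus up to homeomorphism. This was Waldhausen's conjecture; see Li \cite{Li}. Counting words gives an explicit rate and an extension to links.

\begin{cor}
Under the hypotheses of Theorem \ref{thm:main}, the number of bridge surfaces for $(M,L)$ of genus $g$ with $2b$ marked points is, up to homeomorphism, at most $C^{\Delta(M,L)}$, where $C$ depends only on $g$ and $b$. \qed
\end{cor}

We end by returning to distance. Assume that $\Sigma$ has at least six marked points if it is a sphere, and at least two if it is a torus. Let $K_V$ and $K_W$ be the sets of curves that bound compressing disks in $V$ and $W$. Let $\mathcal Y$ be the set of isotopy classes of essential subsurfaces that are cut by every curve of $K_V\cup K_W$, including annuli and $\Sigma$ itself. For $Y\in\mathcal Y$, let $d_Y$ be the distance between the subsurface projections of $K_V$ and $K_W$ to $Y$. Thus $d_\Sigma$ is the distance of the bridge surface.

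\begin{cor}
There are constants $\kappa$ and $C$, depending only on $g$ and $b$, such that under the hypotheses of Theorem \ref{thm:main}
$$\sum_{Y\in\mathcal Y,\ d_Y\geq\kappa}d_Y\ \le\ C\,\Delta(M,L).$$
If $\Sigma$ is a sphere, then the sum is also at most $C(\cro(L)+1)$.
\end{cor}

\begin{proof}
Fix a marking $\nu$ of $\bdd V_0$ whose pants curves bound compressing disks in $V_0$, and let $\phi$ be a shortest gluing map. Then $d_Y$ is at most the distance in $Y$ between the two copies of $\nu$, which differ by $\phi$. By the distance formula of Masur and Minsky \cite[Theorem 6.12]{MM}, for large $\kappa$ the sum of those distances that are at least $\kappa$ is $O(|\phi|+1)$. Now apply Theorem \ref{thm:main} and Corollary \ref{cor:plat}.
\end{proof}

In particular, for fixed $g$ and $b$, the links of \cite{BTY} need a number of tetrahedra that grows at least linearly with their distance. Twisting $n$ times about a fixed curve that is cut by both disk sets, and to which they have bounded projections, leaves the distance bounded but forces linear growth in $n$ as well.

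\end{document}
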